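# The two-phase singular set of the vectorial Bernoulli problem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimizers and Lipschitz almost-minimizers of the vectorial Alt–Caffarelli functional have a unique blow-up at every two-phase singular point, in every dimension. Near a point where the blow-up has rank $j$, the two-phase singular set lies in a single $C^{1,\log}$ manifold of codimension $j$. The top stratum lies locally in a $C^{1,\beta}$ hypersurface. The main tool is a logarithmic epiperimetric inequality that needs no closeness assumption.

## 1. Introduction

### 1.1. The problem and the known results

Let $d\ge2$, $k\ge1$, and let $D\subset\mathbb R^d$ be open. The vectorial Bernoulli problem [CSY, KL, MTV1] concerns local minimizers $U:D\to\mathbb R^k$ of
$$\int |\nabla U|^2+\Lambda\,\mathbf 1_{\{U\ne0\}} .$$
It is the local model for the optimization of Dirichlet eigenvalues.

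Minimizers are locally Lipschitz. Their free boundary consists of a smooth part, a small set of singularities modelled on one-phase cones, and the *two-phase singular set* [MTV2]
$$\Sigma=\{x\in D:\ U(x)=0\text{ and }\{U=0\}\text{ has Lebesgue density }0\text{ at }x\}.$$
This set, also denoted $\mathrm{Sing}_2$, contains the branching points and can have dimension $d-1$. The best previous results on it, stated for minimizers, are the following.

* For $d=2$, blow-ups are unique and $\Sigma$ lies in countably many $C^{1,\alpha}$ curves (Spolaor–Velichkov [SpV]).
* For $k=1$, the free boundary near $\Sigma$ is a union of two $C^{1,\alpha}$ graphs (De Philippis–Spolaor–Velichkov [DSV]).
* In general, blow-ups at points of $\Sigma$ are linear maps whose rank depends only on the point (Mazzoleni–Terracini–Velichkov [MTV2]).
* The stratum of rank $j$ is $(d-j)$-rectifiable, and the blow-up is unique at $\mathcal H^{d-1}$-almost every point of $\Sigma$ (De Philippis–Engelstein–Spolaor–Velichkov [DESV]). The uniqueness statement gives no information on the strata with $j\ge2$.
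* Siclari and Velichkov [SiV1, SiV2] classified the linear minimizers. In particular, every blow-up $Ax$ satisfies $\|A\|_*\ge\sqrt\Lambda$, where $\|A\|_*=\operatorname{tr}\sqrt{A^TA}$.

According to [SiV1], it was not known whether $\Sigma$ is even contained in a regular hypersurface. In [SiV2] (September 2026), the structure of $\Sigma$ is called the main open problem on the regularity of these free boundaries. See also the survey [TV].

### 1.2. New results

We allow variable coefficients. Let $a(x)$ be a positive definite symmetric matrix and $\Lambda(x)$ a positive function, both in $C^{0,\alpha}_{\rm loc}(D)$ with $0<\alpha\le1$. Set
$$\mathcal J(U,G)=\int_G\sum_{i=1}^k\nabla u_i\cdot a\nabla u_i+\Lambda\mathbf 1_{\{U\neq0\}} .$$
A locally Lipschitz map $U$ is an **almost-minimizer** if for every compact $K\subset D$ there are $C_K,r_K>0$ such that
$$\mathcal J(U,B_r(x))\le \mathcal J(V,B_r(x))+C_Kr^{d+\alpha}$$
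whenever $x\in K$, $r<r_K$ and $V-U\in H^1_0(B_r(x);\mathbb R^k)$. Since $\mathcal J(U,B_r(x))=O(r^d)$, multiplicative errors $1+Cr^\alpha$ are included.

**Theorem 1.** *Let $U$ be an almost-minimizer. Then $\Sigma$ is closed in $D$, and $U$ is differentiable at every $x_0\in\Sigma$, with $\nabla U(x_0)\ne0$. In particular, the blow-up at $x_0$ is unique.*

*Let $\Sigma_j=\{x\in\Sigma:\operatorname{rank}\nabla U(x)=j\}$ and $\kappa=2/(d+1)^2$. For every compact $K\subset D$ there are $C,\rho,\beta>0$ such that, for $0<|y|<\rho$:*

*(a) if $x_0\in\Sigma\cap K$, then $|U(x_0+y)-\nabla U(x_0)y|\le C|y|\,\big|\log|y|\big|^{-\kappa}$;*

*(b) if $x_0\in\Sigma_1\cap K$, then $|U(x_0+y)-\nabla U(x_0)y|\le C|y|^{1+\beta}$.*

*Moreover:*

*(c) $\nabla U|_\Sigma$ is continuous. Near each point of $\Sigma_j$, the whole set $\Sigma$ lies in one $(d-j)$-dimensional $C^1$ manifold whose tangent plane has modulus of continuity $C|\log r|^{-\kappa}$. The stratum $\Sigma_1$ is closed in $D$ and lies locally in one $C^{1,\beta}$ hypersurface.*

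For minimizers, the inequality of [SiV2] becomes an equation at genuine branching points.

**Theorem 2.** *Let $U$ be a local minimizer, with $a=I$ and $\Lambda$ constant, and let $x_0\in\Sigma$. Then $U$ is harmonic near $x_0$, or $\|\nabla U(x_0)\|_*=\sqrt\Lambda$.*

The restriction to rank one in Theorem 1(b) is needed: for $2\le j\le d-1$, every power rate can fail on $\Sigma_j$, even for minimizers (Section 8). We do not claim that $\kappa$ or $\beta$ is optimal.

### 1.3. Method

We use the scheme of Spolaor, Trey and Velichkov [STV], developed for planar scalar problems. One freezes the coefficients and tests almost-minimality against an epiperimetric competitor. Weiss' formula then yields a rate of convergence, although $U$ solves no equation. As they observe, the scheme works in any dimension in which an epiperimetric inequality is available. We supply one.

Write $B=B_1$. For $U\in H^1(B;\mathbb R^k)$ put $Z(U)=\{U=0\}\cap B$ and
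$$Q(U)=\int_B|\nabla U|^2-\int_{\partial B}|U|^2,\qquad W(U)=Q(U)-|Z(U)| .$$
Thus $W$ is the Weiss energy for $\Lambda=1$, normalized to vanish on nonzero linear maps.

**Theorem 3.** *Let $\gamma=\frac{d+1}{d+3}$. For every $M$ there is $\varepsilon=\varepsilon(d,k,M)>0$ with the following property. If $z\in H^1(B;\mathbb R^k)$ is one-homogeneous and $\|z\|_{H^1}\le M$, then some $V\in z+H^1_0(B;\mathbb R^k)$ satisfies*
$$W(V)\le W(z)-\varepsilon\,W(z)_+^{1+\gamma}.$$

Logarithmic epiperimetric inequalities, and their integration, are due to Colombo–Spolaor–Velichkov [CSV]. The use of Whitney's theorem follows Caffarelli [C]. Step 2 of Section 5.2 is in the spirit of Monneau's formula [M]. The proof of Theorem 2 sharpens a density-decay argument used by De Philippis–Hirsch–Nahon [DHN].

**Conventions.** $\nabla U$ is the $k\times d$ matrix with rows $\nabla u_i$. It vanishes a.e. on $\{U=0\}$. The norm $\|\cdot\|_p$ is that of $L^p(B)$. The *harmonic replacement* of a map in a ball is the harmonic map with the same trace. We will use the identity
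$$\int(\nabla F)^T:\nabla\xi=\int\operatorname{div}F\,\operatorname{div}\xi\qquad(F\in H^1(B;\mathbb R^d),\ \xi\in H^1_0(B;\mathbb R^d)).\tag{1}$$
We will also use the following interpolation inequality. On a fixed ball or sphere of dimension $m$, if $\sup|g|+\operatorname{Lip}g\le L$, then
$$\sup|g|\le C_L\|g\|_{L^2}^{2/(m+2)}.\tag{2}$$

## 2. Three variations

Define the energy $J$ and the *deficit* $\delta(U)\ge0$ by
$$J(U)=\int_B|\nabla U|^2+\mathbf 1_{\{U\ne0\}},\qquad \delta(U)^2=J(U)-\min_{V\in U+H^1_0}J(V).$$
The minimum exists by the direct method. Since $J-W$ depends only on the trace, $J$ may be replaced by $W$ in the definition of $\delta$.

**Lemma 4.** *Let $\|U\|_{H^1(B)}\le M$, $\delta=\delta(U)$ and $Z=Z(U)$.*

*(i) If $h$ is the harmonic replacement of $U$ in a ball $B'\subset B$, then*
$$\int_{B'}|\nabla(U-h)|^2\le|Z\cap B'|+\delta^2 .$$

*(ii) If $e\in\mathbb R^k$ is a unit vector, $u=e\cdot U$, and $\varphi$ is Lipschitz and vanishes on $\partial B$, then*
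$$\Big|\int_B\nabla u\cdot\nabla(\varphi u)\Big|\le\delta\,\|\nabla(\varphi u)\|_2 .$$

*(iii) If $h$ is the harmonic replacement of $U$ in $B$, then for every $k\times d$ matrix $A$,*
$$\|A^T(U-h)\|_1\le C(d,M)\big(\|\nabla U-A\|_2^2+|Z|+\delta\big).$$

*Proof.* (i) Use $h$, extended by $U$, as a competitor.

(ii) The map $U+t\varphi u\,e$ vanishes on $Z$. Hence, for all $t\in\mathbb R$,
$$0\le\delta^2+2t\int\nabla u\cdot\nabla(\varphi u)+t^2\|\nabla(\varphi u)\|_2^2 .$$
The discriminant is therefore nonpositive.

(iii) Let $\xi\in C^1(\overline B;\mathbb R^d)$ vanish on $\partial B$, with $|\nabla\xi|\le1$. For $|t|\le\frac12$, the map $\Phi_t=\mathrm{id}+t\xi$ is a bi-Lipschitz homeomorphism of $\overline B$ fixing $\partial B$. A change of variables gives $J(U\circ\Phi_t^{-1})=J(U)+tI(\xi)+O(t^2)$, where
$$I(\xi)=\int_B(|\nabla U|^2-\mathbf 1_Z)\operatorname{div}\xi-2(\nabla U^T\nabla U):\nabla\xi .$$
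Thus $|tI(\xi)|\le\delta^2+Ct^2$. Since $\delta^2\le M^2+|B|$, we may take $t=c\delta$, or let $t\to0$ if $\delta=0$. This gives $|I(\xi)|\le C\delta$.

Now substitute $\nabla U=A+(\nabla U-A)$ in $I(\xi)$, and put $F=A^T(U-Ax)$. The terms quadratic in $A$ integrate to zero. By (1), the terms linear in $\nabla U-A$ give
$$2\int\operatorname{div}F\operatorname{div}\xi-(\nabla F)^T:\nabla\xi-\nabla F:\nabla\xi=-2\int\nabla F:\nabla\xi .$$
The remaining terms are bounded by $C(\|\nabla U-A\|_2^2+|Z|)$. As $F-A^T(U-h)$ is harmonic, we obtain
$$\Big|\int\nabla\big(A^T(U-h)\big):\nabla\xi\Big|\le C\big(\|\nabla U-A\|_2^2+|Z|+\delta\big)\|\nabla\xi\|_\infty .$$
Given $g\in L^\infty(B;\mathbb R^d)$, solve $-\Delta\xi=g$ with zero boundary values. Then $\|\xi\|_{C^1}\le C\|g\|_\infty$, and the left side equals $|\int A^T(U-h)\cdot g|$. The claim follows by duality. ∎

The important feature of (iii) is that the right side is *quadratic* in $\nabla U-A$.

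## 3. Proof of Theorem 3

Let $\delta=\delta(z)$, which is bounded in terms of $d$ and $M$. Since $1+\gamma=\frac{2(d+2)}{d+3}$, it suffices to prove
$$W(z)\le C\delta^{\frac{d+3}{d+2}}\tag{3}$$
and take for $V$ a minimizer with the trace of $z$. We may assume $W(z)>\delta^2$. Let $h$ be the harmonic replacement of $z$. Then
$$0<W(z)-\delta^2\le W(h)\le Q(h).\tag{4}$$

Let $A=\nabla h(0)$. After an orthogonal change of coordinates in $\mathbb R^k$, the rows $a_i$ of $A$ are mutually orthogonal. With $\sigma_i=|a_i|\le C$, we then have $|A^Ty|^2=\sum\sigma_i^2y_i^2$. Put $w_i=z_i-h_i$ and $E_i=\|\nabla w_i\|_2^2$.

**Step 1: spherical harmonics.** Let $c_{i,n}$ be the $L^2(\partial B)$ norm of the degree-$n$ component of the trace of $z_i$. Direct computation gives
$$Q(h_i)=\sum_{n\ge0}(n-1)c_{i,n}^2,\qquad Q(z_i)=\sum_{n\ge0}\frac{(n-1)(n+d-1)}d\,c_{i,n}^2,$$
$$E_i=Q(z_i)-Q(h_i)=\frac1d\sum_{n\ge0}(n-1)^2c_{i,n}^2,$$
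$$\|w_i\|_2^2=\sum_{n\ge0} c_{i,n}^2\int_0^1(r-r^n)^2r^{d-1}dr\ge c\sum_{n\ne1}c_{i,n}^2 .$$
Consequently
$$\|z_i-a_i\cdot x\|_{H^1}^2\le CE_i,\qquad Q(h_i)\le dE_i,\qquad Q(h_i)\le C\|w_i\|_2E_i^{1/2}.\tag{5}$$
Nash's inequality for $w_i\in H^1_0(B)$ reads $\|w_i\|_2\le C\|w_i\|_1^{2/(d+2)}\|\nabla w_i\|_2^{d/(d+2)}$. Hence
$$Q(h_i)\le C\|w_i\|_1^{\frac2{d+2}}E_i^{\frac{d+1}{d+2}}.\tag{6}$$

**Step 2: outer variations.** For $\varphi=1-|x|$, homogeneity gives
$$\int_B\nabla z_i\cdot\nabla(\varphi z_i)=\int_B\Big(\varphi|\nabla z_i|^2-\frac{z_i^2}{|x|}\Big)=\frac{Q(z_i)}{d+1}.$$
By Lemma 4(ii) and (5),
$$|Q(z_i)|\le C\delta\|z_i\|_{H^1}\le C\delta\,(\sigma_i+E_i^{1/2}).\tag{7}$$
In particular $Q(z)\le C\delta$. Since $Q(h)>0$ and $W(z)>0$,
$$\sum_iE_i=Q(z)-Q(h)\le C\delta,\qquad |Z(z)|=Q(z)-W(z)\le C\delta .$$

**Step 3: inner variations.** By these bounds, (5) and Lemma 4(iii),
$$\sigma_i\|w_i\|_1\le C\delta\qquad\text{for every }i.\tag{8}$$

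**Step 4: conclusion.** Consider an index $i$ with $Q(h_i)>0$. Then $E_i\le Q(z_i)$, so (7) gives $E_i\le C\delta(\sigma_i+\delta)$.

If $\sigma_i\le\delta$, then $Q(h_i)\le C\delta^2$ by (5). If $\sigma_i>\delta$, then (6) and (8) give
$$Q(h_i)\le C\Big(\frac\delta{\sigma_i}\Big)^{\frac2{d+2}}(\delta\sigma_i)^{\frac{d+1}{d+2}}=C\sigma_i^{\frac{d-1}{d+2}}\delta^{\frac{d+3}{d+2}}\le C\delta^{\frac{d+3}{d+2}} .$$
Summing over these indices and using (4) proves (3). ∎

## 4. Uniqueness of blow-ups and Theorem 1(a)

Fix a compact $K\subset D$ and $x_0\in\Sigma\cap K$. The constants in Sections 4 and 5 do not depend on $x_0$.

**Freezing the coefficients.** As in [STV], set
$$U_r(x)=\frac{U(x_0+r\,a(x_0)^{1/2}x)}{r\,\Lambda(x_0)^{1/2}} .$$
There are $L,C_0\ge1$ and $r_0\in(0,1)$ such that, for $r\le r_0$,
$$U_r(0)=0,\qquad|\nabla U_r|\le L\ \text{ in }B,\qquad\delta(U_r)^2\le C_0r^\alpha.\tag{9}$$
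To see the last bound, take a minimizer of $J$ with the trace of $U_r$. Transfer it to the ellipsoid $x_0+ra(x_0)^{1/2}B$, and extend it by $U$ to a ball $B_{Cr}(x_0)$. Both this competitor and $U$ have energy $O(r^d)$ in that ball. Freezing $a$ and $\Lambda$ at $x_0$ therefore changes each energy by $O(r^{d+\alpha})$. Almost-minimality and rescaling give (9).

**Blow-ups are linear.** Since $x_0\in\Sigma$, we have $|Z(U_r)|\to0$. By Lemma 4(i), the $H^1(B)$ distance from $U_r$ to its harmonic replacement tends to zero. By scaling, the same holds in every $B_R$.

Hence every sequence $r_j\to0$ has a subsequence along which $U_{r_j}$ converges, locally uniformly and in $H^1_{\rm loc}(\mathbb R^d)$, to a Lipschitz harmonic map vanishing at $0$. Such a map is linear, say $Ax$. It follows that $W(U_r)\to0$ as $r\to0$.

**Nondegeneracy.** Every such limit satisfies
$$|A|\ge c(d)>0,\qquad\text{and}\qquad|A|\ge1\ \text{ if }\operatorname{rank}A=1.\tag{10}$$
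Indeed, let $g$ be Lipschitz with compact support in $B$. Let $\zeta\in C_c^\infty(B)$ equal $1$ on a ball $B_t\supset\operatorname{supp}g$. Compare $U_{r_j}$ with $Ax+g+(1-\zeta)(U_{r_j}-Ax)$. Since $J(U_{r_j})\to(|A|^2+1)|B|$, letting $j\to\infty$ and then $t\to1$ gives
$$|\{Ax+g=0\}\cap B|\le\|\nabla g\|_2^2 .$$
Fix $0\le\psi\in C_c^\infty(B)$ with $\psi=1$ on $B_{1/2}$. The choice $g=-\psi Ax$ gives $|A|\ge c(d)$.

If $A$ has rank one, rotate so that $Ax=\sigma x_d\,e$ with $|e|=1$ and $\sigma=|A|$. Choose $g=-\sigma e\max\{-s\psi,\min\{x_d,s\psi\}\}$. For $F_s=\{|x_d|\le s\psi\}\cap B$ we get $|F_s|\le\sigma^2|F_s|+Cs^2$. As $|F_s|\ge cs$ for small $s$, letting $s\to0$ gives $\sigma\ge1$.

**Decay of the energy.** Let $z_r$ be the one-homogeneous extension of $U_r|_{\partial B}$. Then $\|z_r\|_{H^1}\le CL$. The function $r\mapsto W(U_r)$ is locally Lipschitz. Weiss' identity [W, STV], valid for every Lipschitz map, states that for a.e. $r$
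$$r\frac{d}{dr}W(U_r)=d\big(W(z_r)-W(U_r)\big)+\|r\partial_rU_r\|^2_{L^2(\partial B)} .$$
Theorem 3 and (9) give
$$W(z_r)-W(U_r)\ge\varepsilon W(z_r)_+^{1+\gamma}-C_0r^\alpha.\tag{11}$$
Put $f(r)=W(U_r)+\alpha^{-1}(dC_0+1)r^\alpha$. Then
$$rf'(r)\ge d\varepsilon W(z_r)_+^{1+\gamma}+r^\alpha+\|r\partial_rU_r\|^2_{L^2(\partial B)} .$$
Since $f(0+)=0$, we have $f>0$. By (11), $f\le W(z_r)_++Cr^\alpha$. Therefore
$$rf'\ge cf^{1+\gamma}+\|r\partial_rU_r\|^2_{L^2(\partial B)}.\tag{12}$$
Write $t=\log(r_0/r)$. Integrating (12) between $r$ and $r_0$ gives $f(r)\le Ct^{-1/\gamma}$.

If $r'$ corresponds to $t'\in[t,2t]$, then Cauchy–Schwarz and (12) give
$$\|U_r-U_{r'}\|_{L^2(\partial B)}\le\big(t\,f(r)\big)^{1/2}\le Ct^{-1/(d+1)} .$$
We sum this over the intervals $[2^it,2^{i+1}t]$, $i\ge0$. The whole family $U_r$ thus converges in $L^2(\partial B)$, necessarily to a linear map $A_\infty x$, and
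$$\|U_r-A_\infty x\|_{L^2(\partial B)}\le C\big(\log(r_0/r)\big)^{-1/(d+1)}.$$
By (2) on $\partial B$, applied at all radii up to $r$,
$$\|U_r-A_\infty x\|_\infty\le C|\log r|^{-\kappa}\qquad(r\le r_0^2).\tag{13}$$
This proves Theorem 1(a), with $\nabla U(x_0)=\Lambda(x_0)^{1/2}A_\infty a(x_0)^{-1/2}$. By (10), $|\nabla U|$ is bounded away from zero on $\Sigma\cap K$. ∎

## 5. A power rate at rank-one points

The proof combines two facts. A slope larger than $1$ forces the zero set to be small (Lemma 5). Conversely, slow convergence forces the slope to be larger than $1$ (inequality (20)).

### 5.1. Supercritical slopes

**Lemma 5.** *Let $|\nabla U|\le L$ in $B$, $\delta=\delta(U)$ and $Z=Z(U)$. Let $e\in\mathbb R^k$ be a unit vector, and let $\ell$ be an affine function with $\sigma=|\nabla\ell|\in[1,L]$. Then $v=e\cdot U-\ell$ satisfies*
$$(\sigma^2-1)\,|Z\cap B_{1/4}|\le C(d,L)\big(\|v\|_1+\delta^{2/(d+2)}\big)^2 .$$

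*Proof.* For $\tilde v\in v+H^1_0(B)$, use $U+(\tilde v-v)e$ as a competitor. Since $\ell$ is harmonic, with $G=\{\tilde v\ne v\}$ we get
$$\int_G|\nabla v|^2\le\int_G|\nabla\tilde v|^2+|Z\cap G|+\delta^2.\tag{14}$$
Let $H=\sup_{B_{1/2}}|v|$ and $\zeta=(4|x|-1)_+$. Take $\tilde v=\max\{-H\zeta,\min\{v,H\zeta\}\}$ in $B_{1/2}$, and $\tilde v=v$ elsewhere. We have $|\nabla v|=\sigma$ a.e. on $Z$, and $Z\cap B_{1/4}\subset G\cup\{\ell=0\}$. So (14) gives
$$(\sigma^2-1)|Z\cap B_{1/4}|\le CH^2+\delta^2 .$$
As $\delta\le C$, it remains to prove that $H\le C(\|v\|_1+\delta^{2/(d+2)})$.

Assume $v\not\equiv0$. Let $y$ maximize $(1-|x|)^d|v(x)|$, and put $\rho=(1-|y|)/2$ and $\mu=|v(y)|$. Then $|v|\le2^d\mu$ in $B_\rho(y)$, and $H\le4^d\rho^d\mu$. It suffices to prove
$$\mu\le C\Theta,\qquad\text{where }\Theta=\rho^{-d}\|v\|_1+\delta^{2/(d+2)}.\tag{15}$$

Changing the signs of $e$ and $\ell$ if necessary, assume $v(y)=-\mu$. Choose coordinates $(x',x_d)$ centred at $y$ in which $\ell=\sigma(x_d-p)$. Fix $s>0$ by $s^2=2^{-d-6}/d$.

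If $2^d\mu\ge s\rho/4$, then the Lipschitz bound gives $|v|\ge\mu/2$ on a ball of radius $c\rho$, and (15) follows. So assume $2^d\mu<s\rho/4$. Since $|\ell|=|v|$ on $Z$,
$$Z\cap B_\rho\subset\{|x_d-p|<s\rho/4\}.$$

*Away from this slab.* Let $x\in B_{3\rho/4}$ with $|x_d-p|\ge s\rho$, and put $r=s\rho/2$. The ball $B_r(x)\subset B_\rho$ misses $Z$. Let $g$ be the harmonic replacement of $v$ there, and set $w(\xi)=r^{-1}(v-g)(x+r\xi)$ for $|\xi|<1$.

Lemma 4(i) and Poincaré's inequality give $\|w\|_2\le C\delta r^{-d/2}$. By the maximum principle and interior estimates, $|w|\le CL$, and $|\nabla w|\le CL$ for $|\xi|<\frac12$. The mean value property of $g$ and (2) give
$$\Big|v(x)-\frac1{|B_r|}\int_{B_r(x)}v\Big|\le Cr\big(|w(0)|+\|w\|_1\big)\le Cr\|w\|_2^{2/(d+2)}\le C\delta^{2/(d+2)} .$$
Hence $|v(x)|\le C_1\Theta$ at all such $x$. This proves (15) if $|p|\ge s\rho$. We may therefore assume that $|p|<s\rho$ and $C_1\Theta\le\mu/4$.

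*Near the slab.* The cylinder $\mathcal C=\{|x'|<\rho/2,\ |x_d-p|<s\rho\}$ contains $0$, and its closure lies in $B_{3\rho/4}$. Define
$$\phi=-\frac\mu4+\frac{2^{d+2}\mu}{\rho^2}\Big(-|x'|^2+d\big[(x_d-p+s\rho)^2-4s^2\rho^2\big]\Big).$$
On the top and bottom of $\mathcal C$ we have $\phi\le-\mu/4\le v$. On its side we have $\phi\le-2^d\mu\le v$. Moreover $\phi(0)\ge-\mu/2$, and in $\mathcal C$
$$\Delta\phi\ge\mu,\qquad\partial_d\phi\ge0,\qquad|\nabla\phi|\le C .$$
Thus $\psi=(\phi-v)_+\mathbf 1_{\mathcal C}$ is $C$-Lipschitz on $\mathbb R^d$ and $\psi(0)\ge\mu/2$. In particular $\int\psi\ge c\mu^{d+1}$.

Apply (14) with $\tilde v=v+\psi$ and integrate by parts:
$$\int|\nabla\psi|^2+2\int\psi\,\Delta\phi\le|Z\cap\{\psi>0\}|+\delta^2 .$$
Almost everywhere on $Z\cap\{\psi>0\}$ we have $\partial_d\psi=\partial_d\phi+\sigma\ge1$. So the first integral is at least the measure on the right. Therefore $c\mu^{d+2}\le\delta^2$, which proves (15). ∎

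### 5.2. Proof of Theorem 1(b)

Let $x_0\in\Sigma_1\cap K$, and let $\theta\le\frac18$ be a constant chosen below. In this subsection, $U_n$ denotes the rescaling $U_r$ with $r=\theta^n$, and $\delta_n=\delta(U_n)$. Let $\Pi$ be the $L^2(B)$ projection onto affine maps. It is bounded from $L^1(B)$ to $C^1(\overline B)$. Put
$$A_n=\nabla\Pi U_n=\frac{d+2}{|B|}\int_BU_n\otimes x,\qquad V_n=U_n-\Pi U_n,$$
$$E_n=\|\nabla V_n\|_2^2,\qquad\eta_n=\|A_n^TV_n\|_1,\qquad m_n=|Z(U_n)\cap B_{1/4}| .$$
Let $\sigma_n$ be the largest singular value of $A_n$. By (13) and (10), $A_n\to A_\infty$ and $\sigma_n\to\sigma_\infty\ge1$.

These limits, and all terms $o(1)$ below, are uniform in $x_0$. We take $n\ge n_0$, with $n_0$ large and independent of $x_0$. Then $\frac12\le\sigma_n\le C$. Since $\nabla V_n=-A_n$ a.e. on $Z(U_n)$, we also have $|Z(U_n)|\le4E_n$.

With $Sg(x)=g(\theta x)/\theta$, we have
$$V_{n+1}=(I-\Pi)SV_n,\qquad A_{n+1}-A_n=\nabla\Pi SV_n.\tag{16}$$
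By Poincaré's inequality,
$$\|V_n\|_1+\|V_{n+1}\|_1+|A_{n+1}-A_n|\le C_\theta E_n^{1/2}.\tag{17}$$

**Step 1: decay up to the measure of the zero set.** If $g$ is harmonic in $B_{1/4}$, interior estimates give
$$\|\nabla(I-\Pi)Sg\|_2\le C\theta\|\nabla g\|_{L^2(B_{1/4})},\qquad\|(I-\Pi)Sg\|_1\le C\theta\|g\|_{L^1(B_{1/4})},$$
with $C$ independent of $\theta$. Apply the first estimate to the harmonic replacement of $V_n$ in $B_{1/4}$. By Lemma 4(i),
$$E_{n+1}\le C\theta^2E_n+C_\theta(m_n+\delta_n^2).$$
Apply the second to the harmonic replacement $g$ of $A_n^TV_n$ in $B$. Lemma 4(iii) gives $\|A_n^TV_n-g\|_1\le C(E_n+\delta_n)$. By (16) and (17),
$$\eta_{n+1}\le\|(I-\Pi)S(A_n^TV_n)\|_1+C_\theta E_n\le C\theta\eta_n+C_\theta(E_n+\delta_n).$$
Fix $\theta$ so that $C\theta$, $C\theta^2$ and $\theta^{\alpha/(d+2)}$ are at most $\frac18$. Then fix $N\ge\max\{1,8C_\theta\}$ and put
$$X_n=\eta_n+NE_n+\theta^{n\alpha/(d+2)}>0 .$$
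By (9), $\delta_n=o(1)X_n$ and $\delta_n^{2/(d+2)}\le CX_n$. Hence
$$X_{n+1}\le\tfrac14X_n+C_2m_n.\tag{18}$$

**Step 2: the zero set lowers the slope.** We claim that
$$\sigma_n-\sigma_{n+1}\ge c\,m_n-o(1)X_n.\tag{19}$$
Choose a unit vector $e$ with $A_{n+1}A_{n+1}^Te=\sigma_{n+1}^2e$. Put
$$b=A_{n+1}^Te,\qquad u=e\cdot U_n,\qquad v=u-b\cdot x .$$
Then $|b|=\sigma_{n+1}$, and $\|v\|_\infty=o(1)$ by (13).

For all $y\in\mathbb R^k$ we have $|e\cdot y|\le2|A_{n+1}^Ty|$. So (17) gives $\|e\cdot V_n\|_1\le2\eta_n+CE_n\le CX_n$. By (16), also $|(A_{n+1}-A_n)^Te|\le CX_n$. If $\bar v$ is the mean of $v$ on $B$, then $v-\bar v=e\cdot\big(V_n-(A_{n+1}-A_n)x\big)$. Therefore
$$\|v-\bar v\|_1\le CX_n .$$

Consider the radial weight
$$\varphi(x)=\frac1{|B|}\int_{|x|}^1s\big(\max\{s,\theta\}^{-d-2}-1\big)\,ds .$$
It belongs to $C^{1,1}(\overline B)$, is positive in $B$, and vanishes together with its gradient on $\partial B$. Moreover
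$$\Delta(\varphi x_i)=\frac{d+2}{|B|}\big(1-\theta^{-d-2}\mathbf 1_{B_\theta}\big)x_i .$$
Using this identity, $b\cdot x=u-v$ and $\int_B\Delta\varphi=0$, we find
$$\begin{aligned}e\cdot(A_n-A_{n+1})b&=-\int_B\nabla u\cdot\nabla(\varphi\,b\cdot x)\\&=-\int_B\nabla u\cdot\nabla(\varphi u)+\int_B\varphi|\nabla v|^2-\frac12\int_B(v^2-\bar v^2)\Delta\varphi .\end{aligned}$$
We estimate the three terms in the last line.

* The first is $O(\delta_n)=o(1)X_n$, by Lemma 4(ii).
* The second is at least $cm_n$, because $\nabla v=-b$ a.e. on $Z(U_n)$.
* The third has absolute value at most $C\|v\|_\infty\|v-\bar v\|_1=o(1)X_n$.

The left side is at most $\sigma_{n+1}(\sigma_n-\sigma_{n+1})$. This proves (19).

Combining (18) and (19), we find $c_3>0$ such that, for $n\ge n_0$,
$$\sigma_n-\sigma_{n+1}\ge c_3\big(X_{n+1}-\tfrac12X_n\big).$$
Sum over a finite range of indices and pass to the limit, using $\sigma_\infty\ge1$. This shows that $T_n=\sum_{j\ge n}X_j$ is finite and that
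$$\sigma_n-1\ge c_3\big(\tfrac12T_n-X_n\big).\tag{20}$$
In particular $T_{n_0}\le C$.

**Step 3: geometric decay.** We claim that $X_n\ge\tau T_n$ for all $n\ge n_0$, for a small constant $\tau\in(0,\frac14]$.

Suppose that $X_n<\tau T_n$. Then (20) gives $\sigma_n-1\ge c_3T_n/4>0$. Choose a unit vector $e$ with $A_nA_n^Te=\sigma_n^2e$, and apply Lemma 5 to $U_n$ with $\ell=e\cdot\Pi U_n$. Since $|\nabla\ell|=\sigma_n$ and $\|e\cdot V_n\|_1\le\eta_n$, we obtain
$$m_n\le\frac{CX_n^2}{\sigma_n-1}\le C\tau X_n .$$
If $\tau$ is small, (18) gives $X_{n+1}\le\frac12X_n$. As $T_{n+1}=T_n-X_n\ge\frac12T_n$, it follows that $X_{n+1}<\tau T_{n+1}$.

By induction, $X_{j+1}\le\frac12X_j$ for all $j\ge n$. Hence $T_n\le2X_n$, contradicting $X_n<\frac14T_n$. The claim follows.

Thus $T_{n+1}\le(1-\tau)T_n$, and $E_n\le C(1-\tau)^n$. By (17),
$$\|\nabla U_n-A_\infty\|_2\le C(1-\tau)^{n/2}.$$
Since $\nabla U_n$ is uniformly bounded, $\|\nabla U_n-A_\infty\|_{2d}\le C(1-\tau)^{n/(2d)}$. As $U_n(0)=0$, Morrey's inequality gives the same bound for $\|U_n-A_\infty x\|_\infty$. This is Theorem 1(b), with $\beta$ defined by $\theta^\beta=(1-\tau)^{1/(2d)}$. ∎

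## 6. End of the proof of Theorem 1

Let $x_i\in\Sigma$ converge to $x\in D$. Along a subsequence, $\nabla U(x_i)\to A$, and $A\ne0$ by Section 4. The uniform estimate (a) passes to the limit, so $U(x+y)=Ay+o(|y|)$. Hence $U(x)=0$ and $\{U=0\}$ has density zero at $x$. Thus $\Sigma$ is closed in $D$.

Put $\omega(r)=|\log r|^{-\kappa}$. Let $x,y\in\Sigma\cap K$ with $r=|x-y|$ small. Comparing the expansions at $x$ and at $y$ on the ball $B_r(x)$ gives
$$|\nabla U(x)-\nabla U(y)|\le C\omega(r),\qquad|\nabla U(x)(y-x)|\le Cr\,\omega(r).$$
These are the hypotheses of the Whitney–Glaeser extension theorem [G] for the jets $(0,\nabla U(x))$ on the compact set $\Sigma\cap K$. The modulus $\omega$ is concave near $0$. The theorem gives $F\in C^{1,\omega}(\mathbb R^d;\mathbb R^k)$ with $F=0$ and $\nabla F=\nabla U$ on $\Sigma\cap K$.

Let $x_0\in\Sigma_j$, and let $K$ be a closed ball centred at $x_0$. Choose $j$ components of $F$ whose gradients are independent at $x_0$. By the implicit function theorem, their common zero set near $x_0$ is a $C^{1,\omega}$ manifold of dimension $d-j$. It contains $\Sigma$ near $x_0$.

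The set $\Sigma_1$ is closed because $\nabla U|_\Sigma$ is continuous and nowhere zero. The same argument on $\Sigma_1\cap K$, with (b) and $\omega(r)=r^\beta$, gives the $C^{1,\beta}$ hypersurface. ∎

## 7. Proof of Theorem 2

Normalize $\Lambda=1$, and let $A=\nabla U(x_0)$ and $Z=\{U=0\}$. By the result of [SiV2] recalled in Section 1.1, $\|A\|_*\ge1$. Assume $\|A\|_*>1$. We show that $U$ is harmonic near $x_0$.

The singular value decomposition gives a $d\times k$ matrix $R$ of operator norm $1$ with $\operatorname{tr}(RA)=\|A\|_*$. Fix $q\in(1,\|A\|_*)$ and $t\in(0,1)$ such that $\lambda=q^{-2}t^{-d}<1$. Put
$$m(y,r)=\frac{|Z\cap B_r(y)|}{|B_r|},\qquad G(y,r)=\Big(\frac1{|B_r|}\int_{B_r(y)}|\nabla U-A|^2\Big)^{1/2}.$$
Let $h$ be the harmonic replacement of $U$ in $B_r(y)$. The function $|\nabla h-A|^2$ is subharmonic, and its mean over $B_r(y)$ is at most $G(y,r)^2$. With Lemma 4(i), this gives
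$$G(y,tr)\le G(y,r)+t^{-d/2}m(y,r)^{1/2}.\tag{21}$$

By interior estimates, there is $\epsilon>0$ such that $G(y,r)\le\epsilon$ implies $\operatorname{tr}(R\nabla h)\ge q$ in $B_{tr}(y)$. In that case, (1) and Lemma 4(i) give
$$q^2|Z\cap B_{tr}(y)|\le\int_{B_r(y)}\big(\operatorname{div}R(U-h)\big)^2\le\int_{B_r(y)}|\nabla(U-h)|^2\le|Z\cap B_r(y)| .$$
That is,
$$G(y,r)\le\epsilon\quad\Longrightarrow\quad m(y,tr)\le\lambda\,m(y,r).\tag{22}$$

By Section 4, $G(x_0,2r)$ and $m(x_0,2r)$ tend to zero with $r$. So for some $r>0$ and all $y\in B_r(x_0)$,
$$G(y,r)+\frac{t^{-d/2}}{1-\sqrt\lambda}\,m(y,r)^{1/2}\le\epsilon .$$
Induction with (21) and (22) gives $G(y,t^nr)\le\epsilon$ and $m(y,t^nr)\le\lambda^nm(y,r)$ for all $n$. Thus $Z$ has no density point in $B_r(x_0)$, so $|Z\cap B_r(x_0)|=0$. By Lemma 4(i), $U$ is harmonic in $B_r(x_0)$. ∎

## 8. Obstacle problems and failure of the power rate

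Siclari and Velichkov [SiV2] relate the vectorial problem to global solutions of the obstacle problem. The following is a local form of that relation.

**Proposition 6.** *Let $f\in C^{0,\alpha}_{\rm loc}(D)$ be positive. Let $w\in C^{1,1}_{\rm loc}(D)$ satisfy $\Delta w=f$ a.e. on $\{\nabla w\ne0\}$. Then $U=\nabla w$ is an almost-minimizer with $k=d$, $a=I$ and $\Lambda=f^2$. If $f$ is constant, then $U$ is a local minimizer.*

*Proof.* Let $V=U+g$ with $g\in H^1_0(G;\mathbb R^d)$ and $G\Subset D$. Since $\nabla U$ is symmetric, identity (1) on $G$ gives
$$\int_G\nabla U:\nabla g=\int_G\operatorname{div}U\operatorname{div}g,\qquad\int_G|\nabla g|^2\ge\int_G(\operatorname{div}g)^2 .$$
Hence $\int_G|\nabla V|^2-|\nabla U|^2\ge\int_G(\operatorname{div}V)^2-(\operatorname{div}U)^2$. Also, almost everywhere,
$$(\operatorname{div}V)^2+f^2\mathbf 1_{\{V\ne0\}}\ge2f\operatorname{div}V,$$
with equality when $V=U$. Therefore, for any $x_0\in D$,
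$$\mathcal J(V,G)-\mathcal J(U,G)\ge2\int_G\big(f-f(x_0)\big)\operatorname{div}g .$$
The right side vanishes if $f$ is constant. In general, take $G=B_r(x_0)$. We may assume $\mathcal J(V,G)\le\mathcal J(U,G)\le Cr^d$, and then the right side is at least $-Cr^{d+\alpha}$. ∎

Figalli and Serra [FS, Remark 1.2 and Appendix] construct *anomalous points* for the classical obstacle problem. For $2\le j\le d-1$, they obtain a solution $w\ge0$ of $\Delta w=\mathbf 1_{\{w>0\}}$ with a singular point at $0$ and the following properties. The quadratic blow-up $p$ has Hessian of rank $j$, and $w-p$ is not $O(|x|^{2+\beta})$ for any $\beta>0$.

By Proposition 6, $U=\nabla w$ is a minimizer, and $0\in\Sigma_j$. An estimate as in Theorem 1(b) would integrate to $w-p=O(|x|^{2+\beta})$. Hence **Theorem 1(b) fails on each stratum $\Sigma_j$ with $2\le j\le d-1$.**

Proposition 6 also makes Theorem 1 applicable to $C^{1,1}$ solutions of the no-sign obstacle problem $\Delta w=f\mathbf 1_{\{w\ne0\}}$ and of the superconductivity equation $\Delta w=f\mathbf 1_{\{\nabla w\ne0\}}$. Uniqueness of blow-ups for the latter is the subject of [Sc], which we know only by its title. We claim no priority for that special case.
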